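\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\title{The number of knots of the log-concave maximum likelihood estimator:\\ sharp bounds and adaptation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\dist}{{\rm dist}}
\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\rf{\par\noindent\hangafter=1 \hangindent=1.3em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
The logarithm of the log-concave maximum likelihood estimator is piecewise affine. Polyanskiy and Wu conjectured that, for $n$ real observations, it typically has $O(n^{1/5})$ pieces. We prove this with a universal constant and exponential tail bounds, for every log-concave sampling density. If the true log-density has $k$ affine pieces, the bound improves to $O(k\log n)$. The same argument lowers the exponent of the logarithm in the oracle inequality of Kim, Guntuboyina and Samworth from $5/4$ to $1$. Conversely, a weighted approximation of the tail empirical process shows that the number of pieces and $n$ times the squared Hellinger error are always at least of order $\log n$. Thus both extreme orders of growth are determined.
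\end{abstract}

\section{Introduction}

Maximum likelihood estimation of a log-concave density needs no tuning parameter. On the real line, the estimator cuts the sample at certain order statistics, called knots, and fits a log-affine density between successive knots. Its squared Hellinger error has the minimax order $n^{-4/5}$ (Doss and Wellner, 2016; Kim and Samworth, 2016). Much less is known about the size of the fitted model, that is, the number $K_n$ of affine pieces.

For the Grenander estimator of a monotone density, the answer is classical. It has about $\log n$ pieces for uniform samples (Groeneboom and Lopuha\"a, 1993), and of the order $n^{1/3}$ for smooth, strictly decreasing densities (Groeneboom, 2011). For Gaussian mixtures, Polyanskiy and Wu (2020) proved a logarithmic bound on the number of fitted components; see Han et al.\ (2026) for the multivariate problem. In their Section 5.6, Polyanskiy and Wu conjectured that $K_n$ is typically $O(n^{1/5})$ in the log-concave model.

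The known results on knots point in the other direction. D\"umbgen and Rufibach (2009) and Balabdaoui et al.\ (2009) showed that successive knots are close where the true log-density is curved, which bounds $K_n$ from below. Risk bounds do not limit $K_n$ from above, because many tiny changes of slope hardly affect the fit. In convex regression with Gaussian errors, Stein's identity gives access to the number of knots (Meyer and Woodroofe, 2000), but that argument relies on the estimator being a Euclidean projection. We know of no earlier nontrivial upper bound on $K_n$.

We establish the following results.
\begin{itemize}
\item For all log-concave densities, $E(K_n)\le Cn^{1/5}$, and larger values are exponentially unlikely. This order is attained, e.g., for normal samples.
\item If the true log-density has $k$ affine pieces, then $K_n$ and the log-likelihood ratio are both $O(k\log n)$. This improves the risk bound $(k/n)\log^{5/4}(\e n/k)$ of Kim et al.\ (2018) to $(k/n)\log(\e n/k)$, the rate known for convex regression (Bellec, 2018).
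\item For no log-concave density does $K_n$, or $n$ times the squared Hellinger error, grow more slowly than $\log n$.
\end{itemize}

Our lower bounds use a tool from the approach to tail analysis presented by Drees (2011). There a fitted Pareto tail is compared with the data on the quantile scale. The residuals are controlled in a weighted supremum norm, which allows for the small number of extreme observations. If our data are log-losses, each decreasing piece of the log-concave estimator is such a (truncated) Pareto fit, and the knots are thresholds that it selects itself. The weighted approximation shows that a single piece cannot fit over a wide range of ranks, and this gives the lower bounds. For the upper bounds we combine weights on the quantile scale with a new estimate of the joint density of the knot ranks and the changes of slope.

Polyanskiy and Wu also made a conjecture for dimensions $d\ge2$. Our arguments use the ordering of the sample, and we do not address that case.

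Section \ref{sect:basics} describes the estimator on the quantile scale. The upper bounds are given in Section \ref{sect:upper} and the lower bounds in Section \ref{sect:lower}. Section \ref{sect:proofs} contains the proofs.

\section{Basics of log-concave maximum likelihood estimation}
\label{sect:basics}

Let $X_1,\ldots,X_n$, $n\ge4$, be iid with log-concave density $f$ and cdf $F$. Denote their order statistics by $X_{i:n}$ and their empirical cdf by $F_n$. Let $\hat f_n$ maximize the likelihood among all log-concave densities, and let $\hat F_n$ be its cdf. The letters $c$ and $C$ denote positive constants that may change from line to line. They are universal unless stated otherwise.

We use the following result of D\"umbgen and Rufibach (2009, Theorems 2.1 and 2.4). The estimator is unique and vanishes outside $[X_{1:n},X_{n:n}]$. On this interval $\log\hat f_n$ is continuous and piecewise affine, with knots
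$$ \tau_j=X_{i_j:n},\qquad 1=i_0<i_1<\cdots<i_{K_n}=n, $$
where the slope strictly decreases at each interior knot. Moreover,
\begin{equation}\label{eq:char}
 D(x):=\int_{-\infty}^x (F_n-\hat F_n)(v)\,dv\ge0\quad(x\in\R),\qquad D(\tau_j)=0\quad(0\le j\le K_n).
\end{equation}
Integration by parts shows that $\int\varphi\,dF_n\le\int\varphi\,d\hat F_n$ for concave $\varphi$, with equality for $\varphi=\log\hat f_n$. Write $H^2(g,h)=\int(\sqrt g-\sqrt h)^2$ and $\KL(g,h)=\int g\log(g/h)$. As observed by D\"umbgen et al.\ (2011), it follows that
\begin{equation}\label{eq:loss}
 nH^2(\hat f_n,f)\le n\KL(\hat f_n,f)\le\Lambda_n:=\sum_{i=1}^n\log\frac{\hat f_n(X_i)}{f(X_i)}.
\end{equation}

Now pass to the quantile scale and put $t_j:=n\hat F_n(\tau_j)$. Since $D$ is minimal at $\tau_j$,
\begin{equation}\label{eq:ranks}
 t_j=i_j-1+a_j\quad\text{with}\quad a_j\in[0,1],\quad a_0=0,\quad a_{K_n}=1.
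\end{equation}
In particular, $1\le t_j\le n-1$ for the interior knots. The rescaled density quantile function
$$ J(t):=n\hat f_n\big(\hat F_n^\leftarrow(t/n)\big),\qquad 0<t<n, $$
has derivative $(\log\hat f_n)'(\hat F_n^\leftarrow(t/n))$. Thus it is positive, concave and piecewise linear. We measure the change of slope at an interior knot by
$$ \kappa_j:=\frac{J'(t_j-)-J'(t_j+)}{J(t_j)}>0,\qquad 0<j<K_n. $$
Both $t_j$ and $\kappa_j$ are location and scale invariant. The function $(\log J)'$ is decreasing, has jumps $-\kappa_j$, and lies between $-1/(n-t)$ and $1/t$. Therefore
\begin{equation}\label{eq:budget}
 \sum_{j:\ u\le t_j\le n-u}\kappa_j\le\frac2u,\qquad u>0.
\end{equation}

We shall also use two standard facts (Lov\'asz and Vempala, 2007, Section 5; Kim and Samworth, 2016). A log-concave density with standard deviation $\sigma$ is bounded by $1/\sigma$. If it has mean 0 and variance 1, it is bounded by $C\e^{-c|x|}$.

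\section{Upper bounds and adaptation}
\label{sect:upper}

All our upper bounds follow from the next inequality. Its right-hand side does not depend on $f$.

\begin{theorem}\label{theo:density}
Let $m_1,\ldots,m_K$ be positive integers with sum $n-1$. Let $E_m$ be the event that $K_n=K$ and $i_j-i_{j-1}=m_j$ for all $j$. Then, for every measurable $\Phi:(0,\infty)^{K-2}\to[0,\infty)$,
$$ E\Big(\e^{\Lambda_n/2}\,\Phi(\kappa_1,\ldots,\kappa_{K-2})1_{E_m}\Big)
 \le n^CC^K\prod_{j=1}^Km_j^{3/2}\prod_{j=1}^{K-1}\Big(\frac1{m_j}+\frac1{m_{j+1}}\Big)\int\Phi(\kappa)\,d\kappa. $$
For $K\le2$, both $\Phi$ and its integral are to be read as $1$.
\end{theorem}

The proof compares the true likelihood with the maximized one and integrates over all samples that give the same estimate. This device goes back to Barndorff-Nielsen (1983) and Shtarkov (1987); Mourtada (2023) related such integrals to intrinsic volumes in Gaussian models. The additional ingredient here is the inequality in \eqref{eq:char}. Between two knots that are $m$ ranks apart, the integrated residuals must keep their sign, and this costs a factor $m^{-1/2}$. The same constraint appears in the wetting model of Caravenna and Deuschel (2008).

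To sum over the knot ranks, we introduce a weight function $\rho$. One may think of $\rho(t)$ as a tentative distance between successive knots near rank $t$.

\begin{corollary}\label{cor:weighted}
For every function $\rho:[0,n]\to[1,n]$ with Lipschitz constant at most $1$,
$$ \log E\exp\Big(K_n+\frac{\Lambda_n}2-\sum_{j=1}^{K_n-1}\kappa_j\rho(t_j)^{3/2}\Big)\le C\Big(\log n+\int_0^n\frac{dt}{\rho(t)}\Big). $$
\end{corollary}

In view of \eqref{eq:budget}, the weight $\rho(t)=(1+\min(t,n-t))^{4/5}$ balances the sum on the left and the integral on the right. This proves the conjecture.

\begin{theorem}\label{theo:main}
For all $n\ge4$ and all log-concave densities $f$,
$$ \log E\exp(K_n+\Lambda_n/2)\le Cn^{1/5}. $$
In particular, $E(K_n)\le Cn^{1/5}$ and $P\{K_n>Cn^{1/5}+u\}\le\e^{-u}$ for all $u>0$.
\end{theorem}

Let $\mathcal F_k$ denote the class of log-concave densities whose logarithm has at most $k$ affine pieces on the support. Uniform and exponential densities belong to $\mathcal F_1$, and Laplace densities to $\mathcal F_2$. If $f$ is close to $\mathcal F_k$, a weight that grows linearly with the distance from the break points gives a better bound.

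\begin{theorem}\label{theo:adapt}
For all $n\ge4$, all log-concave densities $f$, all $k\ge1$ and all $f_*\in\mathcal F_k$,
$$ \log E\exp(K_n+\Lambda_n/4)\le C\Big(k\log n+(k\log n)^{4/5}\big(nH^2(f,f_*)\big)^{1/5}\Big). $$
Consequently,
\begin{equation}\label{eq:oracle}
 \frac{E(K_n+\Lambda_n)}n\le\min_{1\le k\le n}\Big(\frac{Ck}n\log\frac{\e n}k+\inf_{f_*\in\mathcal F_k}H^2(f,f_*)\Big).
\end{equation}
\end{theorem}

\begin{remark}\rm
Kim et al.\ (2018) proved \eqref{eq:oracle} for $E(\Lambda_n)/n$, with $\log^{5/4}(\e n/k)$ in place of the logarithm and with the larger approximation term $\KL(f,f_*)$. By \eqref{eq:loss}, our bounds also apply to the Kullback--Leibler and Hellinger risks. No bracketing entropy is used in their proofs.
\end{remark}

\section{Lower bounds from the tail of the sample}
\label{sect:lower}

For uniform samples, $\hat f_n$ converges at the parametric rate in total variation (Kim et al., 2018). One might therefore hope to remove the logarithm from Theorem \ref{theo:adapt} altogether. The extreme observations rule this out.

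At a positive fraction of the ranks $s=2,4,8,\ldots$, the integrated tail empirical process is markedly negative. By \eqref{eq:char}, the estimator has to follow each of these fluctuations. If the process is also bounded in a weighted supremum norm, then a piece extending far to both sides of $s$ cannot do so. As in Drees (2011), the weights let us treat all possible endpoints of the piece at once.

\begin{theorem}\label{theo:lower}
There is a universal constant $c>0$ such that
$$ P\big\{K_n\ge c\log n\ \text{ and }\ nH^2(\hat f_n,f)\ge c\log n\big\}\to1 $$
as $n\to\infty$, uniformly over all log-concave densities $f$.
\end{theorem}

\begin{corollary}\label{cor:orders}
The following statements hold with constants depending on $f$.
\begin{enumerate}
\item If $f\in\mathcal F_k$ for some $k$, then $K_n$, $\Lambda_n$ and $nH^2(\hat f_n,f)$ all lie in $[c\log n,C\log n]$ with probability tending to $1$.
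\item If $\log f$ has a continuous, strictly negative second derivative on some open interval, then $K_n\in[cn^{1/5},Cn^{1/5}]$ with probability tending to $1$.
\end{enumerate}
In both cases the expectations have the same orders.
\end{corollary}

\section{Proofs}
\label{sect:proofs}

Throughout, $N$ is a Poisson process of unit rate and $\alpha(t):=N(t)-t$. We first need a weighted persistence bound. The exponent $1/4$ was found by Sinai (1992) for the integrated simple random walk, and Dembo et al.\ (2013) treated general increments. Our first step adapts a convex minorant argument of the kind used by Molchan (2017).

\begin{lemma}\label{lem:persist}
For $T\ge1$ and $|\eps|T\le1/2$,
$$ P\Big\{\int_0^v\frac{1+\alpha(u)}{1+\eps u}\,du\ge0\ \text{ for all }v\le T\Big\}\le CT^{-1/4}. $$
\end{lemma}

\begin{proof}
Fix $b\ge0$, and for $a\in[0,1]$ put
$$ q(a):=P\Big\{\int_0^v(a+\alpha(u))\,du\ge-bv^2\ \text{ for all }v\le T\Big\}. $$
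Let $Y(v):=\int_0^v\alpha(u)\,du+bv^2$ on $[0,T]$. Given a point of $N$ at $v$, the line through $(v,Y(v))$ with slope $Y'(v+)-a$ lies below $Y$ with probability at least $q(a)q(1-a)$. This is because the processes to the right and to the left of $v$ are independent Poisson processes.

The intervals of supporting slopes at different points have disjoint interiors. For $v\in[T/3,2T/3]$ these slopes have modulus at most $6\max|Y|/T$. Summing the lengths of the intervals and applying Mecke's formula gives
$$ \frac T3\int_0^1q(a)q(1-a)\,da\le\frac{12}TE(\max|Y|)\le12(T^{1/2}+bT). $$
For $a\ge1/3$ we have $q(a)\ge(1-\e^{-1/3})q(1)$: if the first point occurs before time $1/3$, restart the process there. Hence
\begin{equation}\label{eq:q}
 q(1)\le C(T^{-1/2}+b)^{1/2}.
\end{equation}

Let $B(S,R)$ be the event that $\int_0^v(1+\alpha)\ge-RT^{-1/2}v^2$ for all $v\le S$. By \eqref{eq:q}, its probability is at most $CR^{1/2}S^{-1/4}$ for $1\le S\le T$ and $R\ge1$. Denote the integral in the lemma by $I(v)$, and put $\alpha^*:=\sup_{[0,T]}|\alpha|$. If $I\ge0$ on $[0,T]$, then
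$$ \int_0^v(1+\alpha)=(1+\eps v)I(v)-\eps\int_0^vI\ge-\frac{1+\alpha^*}Tv^2. $$
So the event in the lemma is contained in the union of $B(T,2)$ and the events $B(T,3R)\cap\{\alpha^*>R\sqrt T\}$, $R=1,2,4,\ldots$.

Put $T_i:=2^{-i}T$ for $0\le i\le l$, where $1\le T_l<2$, and $T_{l+1}:=0$. If $\alpha^*>R\sqrt T$, then for some $i\le l$
$$ \sup_{T_{i+1}\le u\le T_i}|\alpha(u)-\alpha(T_{i+1})|>cR\sqrt T\,2^{-i/8}. $$
By Doob's inequality, this event has probability at most $CR^{-2}2^{-3i/4}$. It is independent of $B(T_{i+1},3R)$, whose probability is at most $CR^{1/2}2^{i/4}T^{-1/4}$ (trivially so for $i=l$). Summing the products over $i$ and $R$ proves the lemma.
\end{proof}

Let $\psi(\beta):=\log\int_0^1\e^{\beta y}\,dy$. The density $g_\beta(y):=\e^{\beta y-\psi(\beta)}$ on $[0,1]$ has cdf $G_\beta$, mean $\mu(\beta)=\psi'(\beta)$ and variance $\sigma^2(\beta)=\psi''(\beta)$. Direct calculation gives
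\begin{equation}\label{eq:tilt}
 g_\beta\le1+|\beta|,\qquad \frac c{(1+|\beta|)^2}\le\sigma^2\le\mu,\qquad(\e^\beta-1)(1-\mu)=\e^\psi-1,
\end{equation}
and $\mu(-\beta)=1-\mu(\beta)\le1/\beta$ for $\beta>0$.

A Poisson process with intensity $Mg_\beta$ has density
$$ \pi_{M,\beta}(y):=\e^{-M}\prod_{i=1}^rMg_\beta(y_i) $$
on the ordered configurations $y=(y_1,\ldots,y_r)$. Let $\mathcal A(M,\beta)$ be the set of configurations such that, for all $v\in[0,1]$,
\begin{equation}\label{eq:arms}
\begin{split}
 \int_0^v\big(1+\#\{i:y_i\le u\}-MG_\beta(u)\big)\,du&\ge0,\\
 \int_v^1\big(1+\#\{i:y_i>u\}-M(1-G_\beta(u))\big)\,du&\ge0.
\end{split}
\end{equation}
For $r\ge1$, let $p_{M,\beta}(r,s)$ be the integral of $\pi_{M,\beta}1_{\mathcal A(M,\beta)}$ over the slice $y_1+\cdots+y_r=s$ with respect to $dy_1\cdots dy_{r-1}$. Note that this is defined for every $s$.

\begin{lemma}\label{lem:slice}
For all $M\ge1$, $r\ge1$ and $\beta,s\in\R$, we have $p_{M,\beta}(r,s)\le C\e^{C|\beta|}M^{-3/2}$.
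\end{lemma}

\begin{proof}
Put $T:=M\e^{-2|\beta|}/4$. If $T<1$, the trivial bound $p_{M,\beta}\le\max g_\beta$ suffices, so assume $T\ge1$. The intensity lies between $M\e^{-|\beta|}$ and $M\e^{|\beta|}$. Hence the interval on which $MG_\beta\le T$ is contained in $[0,1/4]$. In the coordinate $u=MG_\beta(y)$ the intensity equals $Mg_\beta(0)(1+\eps u)$, where $|\eps|T\le|\beta|\e^{-|\beta|}/4\le1/2$. By Lemma \ref{lem:persist}, the first condition in \eqref{eq:arms} implies an event of probability at most $CT^{-1/4}$ that depends only on the points in $[0,1/4]$. The same holds for the second condition and $[3/4,1]$.

The number $N'$ of points in $(1/4,3/4)$ is Poisson distributed with mean $M'\ge M\e^{-|\beta|}/2$. Given $N'=l\ge1$, their sum has a log-concave density with variance at least $cl\e^{-|\beta|}$. This density is therefore bounded by $C\e^{|\beta|}l^{-1/2}$. By Fubini's theorem, the configurations with $N'\ge1$ contribute at most
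$$ CT^{-1/2}\e^{|\beta|}\sup_{l\ge1}l^{-1/2}P\{N'=l\}\le CT^{-1/2}\e^{|\beta|}/M'. $$
Those with $N'=0$ contribute at most $M\e^{|\beta|}\e^{-M'}$, as is seen by bounding the intensity at $y_r$ and integrating out the other points. Both terms satisfy the asserted bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:density}]
By equivariance we may assume that $f$ has mean 0 and variance 1.

\smallskip
{\em Step 1: the pieces.} On $E_m$ put $\lambda_j:=n\hat f_n(\tau_j)$ and
$$ \ell_j:=\tau_j-\tau_{j-1},\qquad\beta_j:=\log\frac{\lambda_j}{\lambda_{j-1}},\qquad M_j:=t_j-t_{j-1}=m_j+a_j-a_{j-1}>0. $$
Let $y^{(j)}$ consist of the $m_j-1$ observations in $(\tau_{j-1},\tau_j)$, rescaled to $(0,1)$, and let $S_j$ be their sum. For $0<u<1$,
$$ n(F_n-\hat F_n)(\tau_{j-1}+\ell_ju)=1-a_{j-1}+\#\{i:y^{(j)}_i\le u\}-M_jG_{\beta_j}(u). $$
Therefore \eqref{eq:char} implies
\begin{equation}\label{eq:block}
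 S_j+a_j=M_j\mu(\beta_j),\qquad y^{(j)}\in\mathcal A(M_j,\beta_j).
\end{equation}
Furthermore,
\begin{equation}\label{eq:lengths}
 \lambda_{j-1}\ell_j=M_j\e^{-\psi(\beta_j)},\qquad\lambda_j\ell_j=M_j\e^{\beta_j-\psi(\beta_j)},
\end{equation}
and, for $j\ge2$,
\begin{equation}\label{eq:kappa}
 \kappa_{j-1}=\frac{1-\e^{-\beta_{j-1}}}{M_{j-1}}-\omega_j\quad\text{with}\quad\omega_j:=\frac{\e^{\beta_j}-1}{M_j}.
\end{equation}

Since $J$ is concave, \eqref{eq:ranks} gives $\lambda_j\ge\sup J/n$ for $0<j<K$. From \eqref{eq:block} we get $\mu(\beta_K)\ge1/n$ and $1-\mu(\beta_1)\ge1/n$. As the sequence $(\lambda_j)$ is unimodal, we conclude that
\begin{equation}\label{eq:beta}
 \sum_{1<j<K}|\beta_j|\le2\log n,\qquad|\beta_1|\le n,\qquad|\beta_K|\le n.
\end{equation}

\smallskip
{\em Step 2: a change of variables.} The ordered sample has density $n!\prod f(x_i)=n!\,\e^{-\Lambda_n}\prod\hat f_n(x_i)$. By \eqref{eq:loss} and $n\ge4$, we have $\e^{-\Lambda_n/2}\le\e^{-2\KL(\hat f_n,f)}$. Use the coordinates $\tau_1$, $\log\ell_j$ and $y^{(j)}$. Apply \eqref{eq:lengths} and \eqref{eq:tilt} to $\lambda_0\ell_1$ and to $\lambda_j\ell_j$, $j\ge2$. Since $\sum M_j=n$ and $n!\,\e^nn^{-n}\le C\sqrt n$, the expectation in the theorem is at most
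\begin{equation}\label{eq:integral}
 C\sqrt n\int_{E_m}\Phi\,\e^{-2\KL(\hat f_n,f)}\,\lambda_1\,d\tau_1\prod_{j=1}^K(1+|\beta_j|)M_j\,\pi_{M_j,\beta_j}(y^{(j)})\,dy^{(j)}\,d\log\ell_j.
\end{equation}

Fix $\tau_1$ and all $y^{(j)}$. By \eqref{eq:block}, $M_j$ and $\beta_j$ are smooth functions of $(a_{j-1},a_j)$. By \eqref{eq:lengths}, $(\log\ell_j)_{1\le j\le K}$ is then a smooth function of $(\log\lambda_1,a_1,\ldots,a_{K-1})$, and we use these as new variables. Now $\log\ell_1+\log\lambda_1$ depends only on $a$, and so does
$$ \log\ell_j-\log\ell_{j+1}=\big(\log M_j+\beta_j-\psi(\beta_j)\big)-\big(\log M_{j+1}-\psi(\beta_{j+1})\big). $$
Thus the modulus of the Jacobian is $|\det\Sigma|$, where $\Sigma$ is the matrix of derivatives of these $K-1$ differences with respect to $a_1,\ldots,a_{K-1}$.

Write $\mu_j=\mu(\beta_j)$ and $\sigma_j^2=\sigma^2(\beta_j)$. Then, with $da_0=da_K=0$,
$$ dM_j=da_j-da_{j-1},\qquad M_j\sigma_j^2\,d\beta_j=(1-\mu_j)\,da_j+\mu_j\,da_{j-1}. $$
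Substitution shows that $\Sigma$ is the symmetric matrix of the nonnegative quadratic form
$$ \sum_{j=1}^K\Big(\frac{(da_j-da_{j-1})^2}{M_j}+\frac{((1-\mu_j)\,da_j+\mu_j\,da_{j-1})^2}{M_j\sigma_j^2}\Big). $$
Its determinant is at most the product of its diagonal entries. Hence, with $e_j:=\max(1,m_j/M_j)$,
\begin{equation}\label{eq:jacobian}
 |\det\Sigma|\le C^K\prod_{j=1}^K(1+|\beta_j|)^4e_j^2\ \prod_{j=1}^{K-1}\Big(\frac1{m_j}+\frac1{m_{j+1}}\Big).
\end{equation}
Note that $e_1=e_K=1$.

\smallskip
{\em Step 3: location and scale.} Fix $a$ and $y$, and put $b:=\lambda_1/n$. Then $\hat f_n(x)=bg(b(x-\tau_1))$ for a fixed log-concave density $g$ with $g(0)=1$. Let $Y$ have density $g$, and let $s:=E|Y-EY|$. The first standard fact of Section \ref{sect:basics} gives $s\le1$. Comparison with a Laplace density shows that $-\int g\log g\le\log(2\e s)$. Since $f(x)\le C\e^{-c|x|}$, we obtain
$$ \e^{-2\KL(\hat f_n,f)}\le C\frac{s^2}{b^2}\e^{-cE|\tau_1+Y/b|}\le C\frac{s^2}{b^2}\e^{-c|\tau_1+EY/b|-cs/b}. $$
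The integral of this bound with respect to $\lambda_1\,d\tau_1\,d\log\lambda_1=n\,d\tau_1\,db$ is at most $Cns\le Cn$. No other factor in \eqref{eq:integral} or \eqref{eq:jacobian} depends on $(\tau_1,\lambda_1)$.

\smallskip
{\em Step 4: integration piece by piece.} By \eqref{eq:beta}, $\prod(1+|\beta_j|)^5\le n^C$. For the same reason we may insert factors $\e^{-C_1|\beta_j|}$, $1<j<K$, with a large universal constant $C_1$, at the cost of another power of $n$. It remains to show that
\begin{equation}\label{eq:remaining}
 \int\Phi\prod_{j=1}^Kw_j\,dy\,da\le n^CC^K\prod_{j=1}^Km_j^{3/2}\int\Phi(\kappa)\,d\kappa,
\end{equation}
where $\Phi$ is extended by zero and
$$ w_j:=\begin{cases}
 \pi_{M_j,\beta_j}(y^{(j)})\,1_{\{|\beta_j|\le n\}},&j\in\{1,K\},\\
 M_je_j^2\,\e^{-C_1|\beta_j|}\big(\pi_{M_j,\beta_j}1_{\mathcal A(M_j,\beta_j)}\big)(y^{(j)}),&1<j<K.
\end{cases} $$
We integrate over $y^{(K)}$ first, and then over $(a_j,y^{(j)})$ for $j=K-1,\ldots,1$.

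For $j\in\{1,K\}$ and $m_j\ge2$, the integral of $w_j$ over each slice $S_j=s$ is at most $\max g_{\beta_j}\le1+n$, and $0\le S_j\le n$. If $m_j=1$, then $w_j\le1$. So each outer piece contributes at most $n(n+1)$.

Let $1<j<K$ and $m_j\ge2$. Then $m_j/2\le M_j\le2m_j$. Hold $a_j$ and the earlier variables fixed. By \eqref{eq:block} and \eqref{eq:kappa}, $\omega_j$ is strictly increasing in $S_j$, and
$$ dS_j=M_j^2\sigma_j^2\e^{-\beta_j}\,d\omega_j. $$
By Lemma \ref{lem:slice}, the image of $w_j\,dy^{(j)}\,da_j$ under $\omega_j$ has a density bounded by $Cm_j^{3/2}$.

Finally, let $1<j<K$ and $m_j=1$. Then $S_j=0$, so $a_j=M_j\mu_j$ and $1-a_{j-1}=M_j(1-\mu_j)$. By \eqref{eq:tilt},
$$ a_j=(1-a_{j-1})\frac{\mu_j}{1-\mu_j},\qquad\omega_j=\frac{\e^{\psi(\beta_j)}-1}{1-a_{j-1}}. $$
For fixed $a_{j-1}$, both are strictly increasing in $\beta_j$, and
$$ \frac{da_j}{d\omega_j}=\frac{M_j^2\sigma_j^2}{\mu_j\e^{\psi(\beta_j)}}\le M_j^2\e^{|\beta_j|}. $$
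Since $M_j\le2$, we have $M_j^3e_j^2\le8$. Thus the image of $w_j\,da_j$ under $\omega_j$ has a bounded density.

In both cases, given the earlier variables, $\kappa_{j-1}$ equals a constant minus $\omega_j$. The $j$th integration is therefore bounded by $Cm_j^{3/2}\int\cdots\,d\kappa_{j-1}$, and \eqref{eq:remaining} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weighted}]
Put $V:=\int_0^ndt/\rho(t)$. For given $m_1,\ldots,m_K$, write $\rho_j:=\rho(i_j)$ and $z_j:=m_j/\rho_{j-1}$. The Lipschitz condition yields $\rho(t_j)\ge\rho_j/2$ and
$$ \rho_j\Big(\frac1{m_j}+\frac1{m_{j+1}}\Big)\le\Big(1+\frac1{z_j}\Big)\Big(1+\frac1{z_{j+1}}\Big),\qquad\log(1+z_j)\le\int_{i_{j-1}}^{i_j}\frac{dt}{\rho(t)}. $$
In particular, $\prod(1+z_j)\le\e^V$.

Apply Theorem \ref{theo:density} with $\Phi(\kappa)=\exp(-\sum_{j\le K-2}\kappa_j(\rho_j/2)^{3/2})$. Since $\rho\le n$, the contribution of $E_m$ to the expectation in the corollary is at most
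$$ n^C\prod_{j=1}^K\frac{Cz_j^{-1/2}(1+z_j)^2}{\rho_{j-1}}\le n^C\e^{AV}\prod_{j=1}^K\frac{Cz_j^{-1/2}(1+z_j)^{2-A}}{\rho_{j-1}} $$
for every $A\ge3$. For fixed $m_1,\ldots,m_{j-1}$, the sum of the $j$th factor over $m_j$ is at most $C\int_0^\infty z^{-1/2}(1+z)^{2-A}\,dz$, because the integrand is decreasing. Choose the universal constant $A$ so large that this is at most $1/2$. Summing over $m_K,\ldots,m_1$ and then over $K$ gives the bound $n^C\e^{AV}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Take $\rho(t)=(1+\min(t,n-t))^{4/5}$, so that $\int_0^ndt/\rho(t)\le Cn^{1/5}$. Group the interior knots according to $2^l\le\min(t_j,n-t_j)<2^{l+1}$. By \eqref{eq:budget},
$$ \sum_j\kappa_j\rho(t_j)^{3/2}\le C\sum_{0\le l\le\log_2n}2^{6l/5}2^{-l}\le Cn^{1/5}. $$
Now apply Corollary \ref{cor:weighted}. As $\Lambda_n\ge0$, the other assertions follow from the inequalities of Jensen and Markov.
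\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:adapt}]
Write $L:=k\log n$ and $h:=\sqrt nH(f,f_*)$. Let $Z$ consist of $0$, $n$ and the integer parts of $n\hat F_n(z)$, where $z$ runs through the at most $k+1$ endpoints of the pieces of $f_*$. We first show that
\begin{equation}\label{eq:curv}
 \sum_j\kappa_j\,\dist(t_j,Z)^{3/2}\le C+C\sqrt{Ln}\,H(\hat f_n,f_*).
\end{equation}
By \eqref{eq:budget}, $\sum\kappa_j\le2$, so we need only consider the set where $\dist(t,Z)\ge8$. Cover it by intervals $Q=[t_Q-u_Q,t_Q+u_Q]$ with $u_Q=\dist(t_Q,Z)/8\ge1$. If the distances of the centers from $Z$ are chosen in geometric progression, then at most $CL$ intervals are needed, and their concentric doubles $2Q$ have bounded overlap.

Put $\kappa_Q:=\sum_{t_j\in Q}\kappa_j$, which is at most $2/u_Q$. By concavity, $J/J(t_Q)\in[1/2,3/2]$ on $2Q$. On the interval $\hat F_n^\leftarrow(2Q/n)$, the density $f_*$ is either zero or log-affine. Let $h_Q^2$ be the integral of $n(\hat f_n^{1/2}-f_*^{1/2})^2$ over this interval. We claim that
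$$ h_Q^2\ge cu_Q^3\kappa_Q^2. $$
If $f_*$ vanishes there, then $h_Q^2=4u_Q$ and the claim holds. Otherwise $\varphi:=\log(f_*/\hat f_n)$ is convex there, and its slope increases by at least $\kappa_QJ(t_Q)/2$ across $Q$. Regard $\varphi$ as a function of $t$. On one of the two components of $2Q\setminus Q$, its derivative has constant sign and modulus at least $\kappa_Q/6$. Hence $|\varphi|\ge\kappa_Qu_Q/24$ on a set of measure at least $u_Q/2$. Since $h_Q^2=\int_{2Q}(1-\e^{\varphi/2})^2\,dt$ and $\kappa_Qu_Q\le2$, the claim follows. The Cauchy--Schwarz inequality now gives \eqref{eq:curv}.

Put $\theta:=1+(h^2/L)^{1/5}$ and $\rho_Z(t):=1+\dist(t,Z)/\theta$. Then $\int_0^ndt/\rho_Z(t)\le C\theta L$. By \eqref{eq:curv}, \eqref{eq:loss} and the triangle inequality,
$$ \sum_j\kappa_j\rho_Z(t_j)^{3/2}\le C+C\theta^{-3/2}\sqrt L\big(\sqrt{\Lambda_n}+h\big)\le\frac{\Lambda_n}4+C\theta L. $$
The random set $Z$ has at most $(n+1)^{k+1}$ possible values. Apply Corollary \ref{cor:weighted} to each of them and add the resulting bounds. This gives $\log E\exp(K_n+\Lambda_n/4)\le C\theta L$, which is the first assertion.

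The inequalities of Jensen and Young then yield $E(K_n+\Lambda_n)\le CL+h^2$. This proves the bound in \eqref{eq:oracle} for $k\le\sqrt n$. For larger $k$ it follows from Theorem \ref{theo:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:lower}]
Let $\Gamma_1<\Gamma_2<\cdots$ be the points of $N$ and put $\nu:=\Gamma_{n+1}$. We may assume that $X_{i:n}=F^\leftarrow(\Gamma_i/\nu)$.

\smallskip
{\em Step 1: the weighted approximation.} Define
$$ \|z\|:=\sup_{t>0}\frac{|z(t)|}{\max(t^{1/4},t^{3/4})},\qquad\Xi(z):=\int_0^1\Big(\frac{z^+(t)}t-\frac{z^-(t)}2\Big)dt,\qquad z_s(t):=\frac{z(st)}{\sqrt s}. $$
The functional $\Xi$ is Lipschitz continuous for this norm. By Koml\'os et al.\ (1976), we can choose a Brownian motion $W$ with $\alpha(t)-W(t)=O(\log t)$ a.s.\ as $t\to\infty$. Both processes are $o(t^{1/4})$ as $t\downarrow0$. Hence $\|\alpha_s-W_s\|\to0$ a.s.\ as $s\to\infty$.

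We have $\|W\|<\infty$ a.s. Also $P\{\Xi(W)<-2\}>0$: adding a drift $-bt$ makes $\Xi$ tend to $-\infty$ as $b\to\infty$, and gives an equivalent law on $[0,1]$. Fix $R$ such that $P\{\|W\|<R-1,\ \Xi(W)<-2\}>0$. Call $s$ {\em good} if it is a power of $2$ in $[n^{1/4},n^{1/2}]$ with
$$ \|\alpha_s\|\le R,\qquad\Xi(\alpha_s)\le-1. $$
The map $W\mapsto W_2$ is ergodic. Therefore, with probability tending to 1, there are at least $c\log n$ good values of $s$, and in addition
$$ \frac1n\le\Gamma_1\le n^{1/8},\qquad\frac n2\le\Gamma_n\le\nu-\frac1n,\qquad(\nu-n)^2\le n\sqrt{\log n}. $$
This event does not depend on $f$. From now on we assume that it occurs and that $n$ is large.

Put $G:=\nu F$, $g:=\nu f$, $\hat g:=n\hat f_n$ and $x(t):=F^\leftarrow(t/\nu)$. The function $1/x'=g\circ x$ is positive and concave on $(0,\nu)$. Hence $L_t:=tx'(t)$ is nondecreasing and $(\nu-t)x'(t)$ is nonincreasing. In particular,
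\begin{equation}\label{eq:xprime}
 \frac{L_s}{2s}\le x'(t)\le\frac{L_s}t,\qquad0<t\le s\le\nu/2.
\end{equation}
For good $s$, put $x_0:=x(s)$ and $h(v):=(x_0-v)^+$. From \eqref{eq:xprime} we obtain
\begin{equation}\label{eq:negative}
 \int_0^s\alpha(t)x'(t)\,dt\le-\sqrt sL_s
\end{equation}
and
\begin{equation}\label{eq:h}
 L_s\frac{s-t}{2s}\le h(x(t))\le L_s\log\frac st,\qquad0<t\le s.
\end{equation}

\smallskip
{\em Step 2: the Hellinger distance.} We have $nF_n=G+\alpha\circ G$ on $(-\infty,X_{n:n}]$. So \eqref{eq:char} and \eqref{eq:negative} imply $\int h(g-\hat g)\ge\sqrt sL_s$. Let $\zeta(t):=|1-(\hat g/g)^{1/2}|(x(t))$. Using $g-\hat g\le2\sqrt g\,|\sqrt g-\sqrt{\hat g}|$ and \eqref{eq:h}, we get
$$ \frac12\le\frac1{\sqrt s}\int_0^s\zeta(t)\log\frac st\,dt\le C\Big(\int_0^s\Big(\frac ts\Big)^{1/2}\zeta^2(t)\,dt\Big)^{1/2}. $$
Square this and sum over the good values of $s$. Since they are powers of 2,
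$$ c\log n\le\int_0^\nu\zeta^2(t)\,dt\le2nH^2(\hat f_n,f)+2(\sqrt\nu-\sqrt n)^2. $$
The last term is at most $2\sqrt{\log n}$, which proves the bound on $H^2$.

\smallskip
{\em Step 3: the knots.} We show that, for a large universal constant $A$ and every good $s$, there is a knot $\tau$ with $G(\tau)\in[s/A,As]$. A knot can serve at most $2\log_2A+1$ good values, so this completes the proof.

Suppose instead that $\tau<\tau'$ are successive knots with $t_-:=G(\tau)<s/A$ and $T:=G(\tau')>As$. Put $d:=G-n\hat F_n$, so that $n(F_n-\hat F_n)=\alpha\circ G+d$. By \eqref{eq:ranks}, $|d|\le1+|\alpha\circ G|$ at both knots. Since $t_-\ge1/n$ and $s\ge n^{1/4}$, for large $A$ and $n$ we have
\begin{equation}\label{eq:left}
\begin{split}
 &(x_0-\tau)|d(\tau)|+\int_0^{t_-}|\alpha|x'\\
 &\qquad\le L_s\Big(1+R\sqrt s\Big(\frac{t_-}s\Big)^{1/4}\Big)\log\frac s{t_-}+4RA^{-1/4}\sqrt sL_s\le\frac{\sqrt sL_s}2.
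\end{split}
\end{equation}
Combining this with $D(x_0)\ge D(\tau)$ and \eqref{eq:negative} gives
\begin{equation}\label{eq:positive}
 \int_\tau^{x_0}h(g-\hat g)=\int_\tau^{x_0}d-(x_0-\tau)d(\tau)\ge\frac{\sqrt sL_s}2.
\end{equation}

The function $\varphi:=\log(g/\hat g)$ is concave on $[\tau,\tau']$, and $g-\hat g\le g\varphi$. By \eqref{eq:h}, the measure with density $hg$ on $[\tau,x_0]$ has mass between $csL_s$ and $sL_s$, and its barycenter $x_1$ satisfies $x_0-x_1\le CL_s$. Jensen's inequality and \eqref{eq:positive} yield $\varphi(x_1)\ge1/(2\sqrt s)$.

Put $r:=T/s>A$ and $L:=L_{T/2}\ge L_s$. Then
\begin{equation}\label{eq:width}
 \tau'-x_1\le CL_s+L\log r+\frac{2L}T\int_{T/2}^T\frac{\nu-T/2}{\nu-t}\,dt\le CL\log r.
\end{equation}
Indeed, the term with the integral is at most $2L$ if $T\le\nu/2$. Otherwise it is at most $4L\log(n\nu)$, and then $r\ge\sqrt n/4$.

Let $z$ be the larger of $x_0$ and $\max\{v\in[x_1,\tau']:\varphi(v)\ge0\}$. We estimate
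$$ I:=\int_\tau^{\tau'}(z-v)(g-\hat g)(v)\,dv $$
in two ways. First, the integral over $[\tau,x_0]$ is positive. If $z=x_0$, this is \eqref{eq:positive}. If $z>x_0$, it follows from \eqref{eq:positive} because $(z-v)/h(v)$ is positive and increasing there, while $g-\hat g$ can only change its sign from minus to plus. On $[x_0,\tau']$, concavity shows that $(z-v)\varphi(v)\ge0$ and
$$ |\varphi(v)|\ge\frac{|z-v|}{2\sqrt s\,(\tau'-x_1)}. $$
Moreover, $|g-\hat g|\ge g\min(|\varphi|,1)/2$, and $x'\ge L/T$ on $[T/4,T/2]$ by \eqref{eq:xprime}. Together with \eqref{eq:width}, this gives
$$ I\ge\frac c{\sqrt s\,L\log r}\int_{T/4}^{T/2}(z-x(t))^2\,dt\ge\frac{c\sqrt s\,Lr}{\log r}. $$

On the other hand, integration by parts and $D(\tau)=D(\tau')$ yield
$$ I=(z-\tau')d(\tau')-(z-\tau)d(\tau)-\int_{t_-}^T\alpha x'. $$
We have $|\alpha|\le R\sqrt s\,r^{3/4}$ on $(0,T]$ and $\int_0^s|\alpha|x'\le4R\sqrt sL_s$. By \eqref{eq:left} and \eqref{eq:width}, it follows that $I\le C\sqrt s\,Lr^{3/4}\log r$. The constants in these two bounds on $I$ do not depend on $A$. As $r>A$, the bounds contradict each other if $A$ is large enough.
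\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orders}]
The first assertion follows from Theorem \ref{theo:adapt} with $f_*=f$, Theorem \ref{theo:lower} and \eqref{eq:loss}. For the second, only the lower bound remains to be shown. Constants may now depend on $f$.

Choose a compact interval of positive length on which $f\ge c$ and $(\log f)''\le-c$. The knots divide it into at most $K_n+2$ subintervals. On a subinterval of length $\ell$, either $\hat f_n=0$, or $\varphi=\log(\hat f_n/f)$ satisfies $\varphi''\ge c$. In the latter case $|\varphi'|\ge c\ell$ on the first or the last quarter, so $|\varphi|\ge c\ell^2$ on a set of measure $\ell/8$. In both cases the subinterval contributes at least $c\ell^5$ to $H^2(\hat f_n,f)$. By convexity,
$$ H^2(\hat f_n,f)\ge c(K_n+2)^{-4}. $$
By Theorem \ref{theo:main} and \eqref{eq:loss}, the left-hand side is at most $Cn^{-4/5}$ with probability tending to 1. Hence $K_n\ge cn^{1/5}$ with probability tending to 1.

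The lower bounds on the expectations follow from those in probability. The upper bounds are contained in Theorems \ref{theo:main} and \ref{theo:adapt}.
\end{proof}

\bigskip
\noindent{\large\bf References}
\parskip1ex

\rf Balabdaoui, F., Rufibach, K., and Wellner, J.A. (2009). Limit distribution theory for maximum likelihood estimation of a log-concave density. {\em Ann.\ Statist.} {\bf 37}, 1299--1331.

\rf Barndorff-Nielsen, O. (1983). On a formula for the distribution of the maximum likelihood estimator. {\em Biometrika} {\bf 70}, 343--365.

\rf Bellec, P.C. (2018). Sharp oracle inequalities for least squares estimators in shape restricted regression. {\em Ann.\ Statist.} {\bf 46}, 745--780.

\rf Caravenna, F., and Deuschel, J.-D. (2008). Pinning and wetting transition for (1+1)-dimensional fields with Laplacian interaction. {\em Ann.\ Probab.} {\bf 36}, 2388--2433.

\rf Dembo, A., Ding, J., and Gao, F. (2013). Persistence of iterated partial sums. {\em Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.} {\bf 49}, 873--884.

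\rf Doss, C.R., and Wellner, J.A. (2016). Global rates of convergence of the MLEs of log-concave and $s$-concave densities. {\em Ann.\ Statist.} {\bf 44}, 954--981.

\rf Drees, H. (2011). Extreme value analysis of actuarial risks: estimation and model validation. arXiv:1103.2872.

\rf D\"umbgen, L., and Rufibach, K. (2009). Maximum likelihood estimation of a log-concave density and its distribution function: basic properties and uniform consistency. {\em Bernoulli} {\bf 15}, 40--68.

\rf D\"umbgen, L., Samworth, R., and Schuhmacher, D. (2011). Approximation by log-concave distributions, with applications to regression. {\em Ann.\ Statist.} {\bf 39}, 702--730.

\rf Groeneboom, P. (2011). Vertices of the least concave majorant of Brownian motion with parabolic drift. {\em Electron.\ J.\ Probab.} {\bf 16}.

\rf Groeneboom, P., and Lopuha\"a, H.P. (1993). Isotonic estimators of monotone densities and distribution functions: basic facts. {\em Statist.\ Neerlandica} {\bf 47}, 175--183.

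\rf Han, Y., Shen, Y., and Wu, Y. (2026). Self-regularization and structural adaptation of NPMLE for Gaussian mixture models in all dimensions. arXiv:2610.40566.

\rf Kim, A.K.H., Guntuboyina, A., and Samworth, R.J. (2018). Adaptation in log-concave density estimation. {\em Ann.\ Statist.} {\bf 46}, 2279--2306.

\rf Kim, A.K.H., and Samworth, R.J. (2016). Global rates of convergence in log-concave density estimation. {\em Ann.\ Statist.} {\bf 44}, 2756--2779.

\rf Koml\'os, J., Major, P., and Tusn\'ady, G. (1976). An approximation of partial sums of independent RV's, and the sample DF. II. {\em Z.\ Wahrsch.\ verw.\ Gebiete} {\bf 34}, 33--58.

\rf Lov\'asz, L., and Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. {\em Random Structures Algorithms} {\bf 30}, 307--358.

\rf Meyer, M., and Woodroofe, M. (2000). On the degrees of freedom in shape-restricted regression. {\em Ann.\ Statist.} {\bf 28}, 1083--1104.

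\rf Molchan, G. (2017). The inviscid Burgers equation with fractional Brownian initial data: the dimension of regular Lagrangian points. {\em J.\ Stat.\ Phys.} {\bf 167}, 1546--1554.

\rf Mourtada, J. (2023). Universal coding, intrinsic volumes, and metric complexity. arXiv:2303.07279.

\rf Polyanskiy, Y., and Wu, Y. (2020). Self-regularizing property of nonparametric maximum likelihood estimator in mixture models. arXiv:2008.08244.

\rf Shtarkov, Yu.M. (1987). Universal sequential coding of single messages. {\em Problems Inform.\ Transmission} {\bf 23}, 175--186.

\rf Sinai, Ya.G. (1992). Distribution of some functionals of the integral of a random walk. {\em Theoret.\ Math.\ Phys.} {\bf 90}, 219--241.

\end{document}
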